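\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\ovl}{\overline}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the growth of the Artin function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
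We determine how fast the function in the strong Artin approximation theorem can grow for power series in $N\geq2$ variables. The best known lower bound was quadratic. We construct polynomials with integer coefficients whose Artin functions, over any field, exceed any prescribed iterate of the $N$-th function of Ackermann's hierarchy. For $N=2$ this means a tower of exponentials of any prescribed height. We prove that this is optimal for equations with algebraic coefficients. For equations with arbitrary power series coefficients and $N\geq 3$, we show that the Artin function can exceed any given function. As an application, the uniform version of Artin's theorem admits no primitive recursive bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field, $\OO_N=\kk[[T_1,\dots,T_N]]$, and $\m$ the maximal ideal of $\OO_N$. The strong approximation theorem is due to M. Artin for equations with polynomial coefficients, and to G. Pfister and D. Popescu in general.

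\begin{theorem}[\cite{Ar1}, \cite{PP}]
Let $f$ be a finite system of polynomials of $\OO_N[X_1,\dots,X_n]$. There is a function $\beta:\N\to\N$ such that, for all $i$, every $y\in\OO_N^n$ with $f(y)\equiv0$ modulo $\m^{\beta(i)+1}$ is congruent modulo $\m^{i+1}$ to a zero of $f$.
\end{theorem}

The least such $\beta$ is the \emph{Artin function} of $f$, or of the ideal that $f$ generates. For $N=1$ it has an affine upper bound, by a theorem of M. J. Greenberg \cite{Gr}. The following problem goes back to Artin \cite{Ar2}.

\medskip
\textbf{Problem:} \textit{How fast can an Artin function grow when $N\geq2$?}
\medskip

An affine bound was conjectured for a long time. The known results on the general problem are the following.
\begin{itemize}
\item[-] G. Rond disproved the conjecture. The Artin function of $X^2-ZY^2$ is at least quadratic if $N\geq2$ and $\operatorname{char}\kk\neq2$ \cite{Ro1}, and so is that of $X_1X_2-X_3X_4$ if $N\geq 3$ \cite{Ro2}.
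\item[-] For $N=2$, under hypotheses on $\kk$, he obtained doubly exponential upper bounds for binomial ideals \cite{Ro4} and for isolated singularities \cite{Ro5}.
\item[-] For polynomial coefficients there is a recursive upper bound, due to D. Lascar \cite{La}.
\end{itemize}
The survey \cite{Ro6} records that no example of faster than quadratic growth was known, and we are not aware of a later one.

Write $F^{\circ h}$ for the $h$-th iterate of a function $F$, and put
$$A_1(n)=2n,\qquad A_{N+1}(n)=A_N^{\circ n}(1).$$
Thus $A_2(n)=2^n$, $A_3(n)$ is a tower of $n$ twos, and so on through Ackermann's hierarchy. Our main result is the following.

\begin{theorem}\label{lower}
For all $N\geq2$ and $h\geq1$ there is a polynomial with coefficients in $\Z$ whose Artin function over $\OO_N$, for every field $\kk$, satisfies
$$\beta(i)\geq A_N^{\circ h}(i)\qquad\text{for all large } i.$$
\end{theorem}

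This is optimal for every $N$:

\begin{theorem}\label{upper}
Let $N\geq 2$ and let $f$ be a finite system of polynomials over $\OO_N$. Assume that
\begin{itemize}
\item[(a)] the coefficients of $f$ are algebraic over $\kk(T_1,\dots,T_N)$, or
\item[(b)] $N=2$ and $\operatorname{char}\kk=0$.
\end{itemize}
Then the Artin function of $f$ is at most $A_N^{\circ h}$ for some $h$.
\end{theorem}

From three variables on, transcendental coefficients allow any growth:

\begin{theorem}\label{wild}
Let $N\geq3$ and let $\kk$ be any field. For every function $\theta:\N\to\N$ there is a polynomial over $\OO_N$ whose Artin function satisfies $\beta(i)\geq\theta(i)$ for all large $i$. Its degree and its number of unknowns do not depend on $\theta$.
\end{theorem}

These theorems settle the problem except in one case: we have no upper bound when $N=2$, the characteristic is positive and the coefficients are transcendental.

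In Section \ref{dioph} we show that one more variable allows us to iterate a rate of diophantine approximation an unbounded number of times (Proposition \ref{iteration}). Theorem \ref{lower} is deduced in Section \ref{plower}. Theorems \ref{upper} and \ref{wild} are proved in Sections \ref{pupper} and \ref{pwild}, which are independent of each other and of Sections \ref{dioph} and \ref{plower}. The last section shows that Lascar's bound cannot be made primitive recursive.

Several ingredients come from earlier work. Equation \eqref{e1} below is a variant of the example of \cite{Ro1}. Detecting the sign of a valuation with a quadratic form is a standard device in work on Hilbert's tenth problem (see \cite{KR}), and Lemma \ref{norm} adapts the Cartan factorization used in algebraic patching \cite{HV}. The proof of Theorem \ref{upper}(a) is Artin's induction with the degrees kept track of. For $N=1$ and $N=2$ such estimates are due to Rond \cite{Ro4}, \cite{Ro5}, and for $N=2$ and $\kk$ infinite, part (a) follows from \cite{Ro5}. In Section \ref{pwild}, the use of endomorphisms of an elliptic curve follows J. Denef \cite{Den}, and Lemma \ref{dense} was suggested by J. Demeyer's use of products of cyclotomic polynomials \cite{Dem}.

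We use the following notation.
\begin{itemize}
\item $\K_N$ is the fraction field of $\OO_N$, $\ord$ is the $\m$-adic order, and $t=T_1$. The order or valuation of a tuple is the minimum over its entries.
\item $\Nm(U,V)=U^2+tUV+tV^2$. By Eisenstein's criterion this form is anisotropic over $\K_N$, in every characteristic.
\item $\CC_N$ is the class of functions bounded by an iterate of $A_N$. For $N\geq2$ we have $A_N(n)\geq2^n$. Hence $\CC_N$ contains $\CC_2$ and is stable under sums, products, exponentiation, composition, and changes of finitely many values.
\end{itemize}

\begin{remark}\label{one}
Replacing two equations $f_1,f_2$ by $\Nm(f_1,f_2)$ keeps the same zeros and loses no approximate zero, so it does not decrease the Artin function. It is therefore enough to prove lower bounds for systems.
\end{remark}

\begin{remark}\label{const}
Let $f$ have coefficients in $\kk[T]$, and regard the $T_j$ as additional unknowns. This gives a system with constant coefficients, whose Artin function is at least that of $f$ for $i\geq1$. Indeed, if $T'\equiv T$ modulo $\m^{i+1}$, then $T'$ is sent to $T$ by a $\kk$-automorphism of $\OO_N$ which is the identity modulo $\m^{i+1}$.
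\end{remark}

\section{Systems without zeros and diophantine approximation}\label{dioph}

\begin{definition}
A finite system $f$ of polynomials of $\Z[T_1,\dots,T_N][Y]$, where $Y$ is a tuple of unknowns, \emph{realizes} $F:\N\to\N$ \emph{in $N$ variables} if there is $n_0$ such that, for every field $\kk$:
\begin{itemize}
\item[(i)] $f$ has no zero with coordinates in $\K_N$;
\item[(ii)] for each $n\geq n_0$ there is $y$ with coordinates in $t^{-n}\OO_N$ such that $f(y)$ has coordinates in $t^{F(n)}\OO_N$.
\end{itemize}
\end{definition}

\begin{lemma}\label{compo}
If $F$ and $G$ are realized in $N$ variables and $F$ tends to infinity, then $G\circ F$ is realized in $N$ variables.
\end{lemma}

\begin{proof}
Let $f(Y)$ realize $F$, and let $g(Z)$, of degree at most $d$, realize $G$. The system
$$f_\mu(Y)=BW_\mu,\qquad B^dg(Z/B)=0$$
has no zero, whether $B=0$ or not. Take $y$ given by (ii) for $f$ and $n$, and $z$ given by (ii) for $g$ and $F(n)$. Put $B=t^{F(n)}$, $Y=y$, $W=f(y)/B$ and $Z=Bz$. The first equations hold exactly, and the others hold modulo $t^{G(F(n))}$.
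\end{proof}

\begin{proposition}\label{iteration}
Let $d\geq6$ and let $G(n)\geq dn$ for large $n$. Suppose that $6G$ is realized in $N\geq1$ variables by a system of degree at most $d$ in the unknowns. Then there are integers $m_1,C\geq1$ such that
$$n\longmapsto G^{\circ\lfloor n/C\rfloor}(m_1)$$
is realized in $N+1$ variables.
\end{proposition}

Put $x=T_{N+1}$. The idea is to glue $n$ approximate zeros, of rapidly increasing precision, into one rational function of $x$ of degree $O(n)$. For $h\in\K_N((x))$, the condition that $1+xh^2$ be a value of $\Nm$ forces $h$ to be regular at $x=0$. This will exclude exact zeros. The next lemma shows that the glued functions satisfy this condition.

Let $\nu$ be the $t$-adic valuation of $\K_N$. For $r\in\N$ let $\nu_r$ be the Gauss valuation of $\K_N(x)$ given by
$$\nu_r\Big(\sum a_lx^l\Big)=\min_l\big(\nu(a_l)+l(r+\tfrac12)\big).$$
For $q\in\N$ put $D_q=x^2-t^{q+1}x+t^{2q+1}$. Then
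\begin{equation}\label{val}
\nu_r(D_q)=2\min(r,q)+1.
\end{equation}

\begin{lemma}\label{norm}
Let $\RR\subset\N$ be finite, $D=\prod_{r\in\RR}D_r$ and $\ell\geq1$. Let $W\in\OO_N[1/t][x]$ satisfy $\deg W<\deg D^\ell$ and
$$\nu_r(W/D^\ell)\geq\ell+1\qquad\text{for all }r\in\RR.$$
Then $D^\ell+W=\Nm(U,V)$ for some $U,V\in\OO_N[x]$.
\end{lemma}

\begin{proof}[Proof of the lemma]
Let $\pi^2-t\pi+t=0$ and $\OO'=\OO_N[\pi]=\kk[[\pi,T_2,\dots,T_N]]$. Denote by a bar the conjugation $\pi\mapsto t-\pi$, so that $\Nm(U,V)=(U+\pi V)(U+\ovl\pi V)$. Extend $\nu$ by $\nu(\pi)=\frac12$. The roots of $D_r$ are $\alpha_r=t^r\pi$ and $\ovl\alpha_r$. If $r\neq q$, a root of $D_r$ and a root of $D_q$ differ by an element of $\kk[[\pi]]$ of valuation $\min(r,q)+\frac12$. The difference $\alpha_r-\ovl\alpha_r$ has valuation $r+\frac12$ or $r+1$. In particular, all these differences are units of $\OO'[1/t]$.

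Put $z_r=t^{r+1}/(x-\alpha_r)$. Let $M$ be the free $\OO'$-module with basis the $z_r^a$, for $r\in\RR$ and $1\leq a\leq\ell$. In the identity
$$z_r\ovl z_q=\frac{t^{q+1}}{\alpha_r-\ovl\alpha_q}\,z_r-\frac{t^{r+1}}{\alpha_r-\ovl\alpha_q}\,\ovl z_q$$
both coefficients lie in $\OO'$. Induction on $a+b$ gives $z_r^a\ovl z_q^{\,b}\in M\oplus\ovl M$ for $1\leq a,b\leq \ell$. Thus $M\cdot\ovl M\subset M\oplus\ovl M$.

For $g\in(M\oplus\ovl M)[1/t]$ let $g_+$ be its component in $M[1/t]$. If $g=\ovl g$, then $g=g_++\ovl{g_+}$. By partial fractions this applies to $g=W/D^\ell$. We claim that $g_+\in tM$. The coefficient of $z_r^a$ in $g_+$ is the coefficient of $u^{-a}$ in the Laurent expansion of $g$ after the substitution $x=\alpha_r+t^{r+1}u$. This substitution turns $W$ into a polynomial in $u$ whose coefficients have valuation at least $\nu_r(W)$. It turns $D$ into $\gamma u$ times a unit of $\kk[[\pi,u]]$, where
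$$\gamma=t^{r+1}\prod_{D(\alpha)=0,\ \alpha\neq\alpha_r}(\alpha_r-\alpha),\qquad \nu(\gamma)\leq\nu_r(D)+1.$$
So the Laurent coefficients have valuation at least $\nu_r(g)-\ell\geq1$. As they lie in $\OO'[1/t]$, the claim follows.

The map $e\mapsto g_+-(e\ovl e)_+$ sends $tM$ to itself and is a $t$-adic contraction. Its fixed point $e$ satisfies $e+\ovl e+e\ovl e=g$, that is, $(1+e)(1+\ovl e)=1+g$. It remains to define $U$ and $V$ by
$$U+\pi V=(1+e)\prod_{r\in\RR}(x-\alpha_r)^\ell\in\OO'[x].$$
\end{proof}

\begin{proof}[Proof of the proposition]
Let $f=(f_\mu)$, in the unknowns $Y=(Y_\lambda)$, realize $6G$. Choose $m_1\geq\max(n_0,8d+1)$ such that $G(m)\geq dm$ for $m\geq m_1$. Put $m_0=0$ and $m_{j+1}=G(m_j)$ for $j\geq 1$. Replace $f$ by $t^{6m_1}f$ and put $y_0=0$. For every $j\geq0$ we then have a tuple $y_j$ such that, coordinatewise,
$$y_j\in t^{-m_j}\OO_N,\qquad f(y_j)\in t^{6m_{j+1}}\OO_N,\qquad m_{j+1}\geq dm_j\geq 6m_j.$$
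Consider the following system, in which $X$ runs over the unknowns $Y_\lambda$, $H$, $Z_\mu$:
\begin{align}
\Theta^2+t\Theta+x&=\Delta Q,\label{e1}\\
\Delta^2+xX^2&=\Nm(U_X,V_X),\label{e2}\\
\Delta^{d+2}f_\mu(Y/\Delta)&=x(\Delta+H)^{d+1}Z_\mu.\label{e3}
\end{align}

\emph{Step 1: the system has no zero over $\K_{N+1}$.} A root of $\Theta^2+t\Theta+x$ in $\K_{N+1}$ would lie in $\OO_{N+1}$, hence in $\m$, and would give $x\in\m^2$. So \eqref{e1} forces $\Delta\neq0$. Embed $\K_{N+1}$ in $\K_N((x))$. As $\Nm$ is anisotropic over $\K_N$, its nonzero values have even order in $x$. If $X/\Delta$ had a pole at $x=0$, then $1+x(X/\Delta)^2$ would have odd order, contrary to \eqref{e2}. So every $X/\Delta$ lies in $\K_N[[x]]$. Dividing \eqref{e3} by $\Delta^{d+2}$ and setting $x=0$, we get a zero of $f$ over $\K_N$, which is impossible.

\emph{Step 2: gluing.} Fix $n\geq1$. Let $\RR=\{9m_j,10m_j:1\leq j\leq n\}$, $D=\prod_{r\in\RR}D_r$ and $\Delta=D^{4d}$. Define
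$$e_j=\Big(\frac{t^{20m_j+1}}{D_{10m_j}}\Big)^4,\qquad y=\sum_{j=1}^n(y_j-y_{j-1})e_j,$$
$$\chi=\prod_{j=1}^n\frac{D_{9m_j}}{D_{10m_j}},\qquad z=\frac{f(y)-f(y_n)}{x\chi^{d+1}}.$$
Let $h$ be $\chi-1$ or a coordinate of $y$ or of $z$. Then $h$ vanishes at $x=\infty$. Since $y$ takes the value $y_n$ at $x=0$, we also have $\Delta h\in\OO_N[1/t][x]$. We claim that
\begin{equation}\label{tame}
\nu_r(h)\geq-4m_j\qquad\text{for } r\in\{9m_j,10m_j\},\ 1\leq j\leq n.
\end{equation}
From \eqref{val} and the definition of $D_q$ we obtain
$$\nu_r(e_l)=8\max(10m_l-r,0),\qquad \nu_r(1-e_l)\geq\max(r-10m_l,0),$$
$$\nu_{9m_j}(\chi)=-2\sum_{l<j}m_l\in[-m_j,0],\qquad \nu_{10m_j}(\chi)=-2\sum_{l\leq j}m_l\in[-3m_j,-2m_j].$$
This proves \eqref{tame} for $\chi-1$.

Let $r=10m_j$. In the sum defining $y$, the terms of index $l\leq j$ have valuation at least $-m_j$. Those of index $l>j$ have valuation at least $79m_l-80m_j\geq0$. Hence $\nu_r(y)\geq-m_j$, and
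$$\nu_r(z)\geq-dm_j-10m_j-\tfrac12+2(d+1)m_j\geq-4m_j.$$

Let $r=9m_j$. We have
$$y-y_{j-1}=\sum_{l\geq j}(y_l-y_{l-1})e_l-\sum_{1\leq l<j}(y_l-y_{l-1})(1-e_l).$$
The terms of the first sum have valuation at least $-m_l+8m_l\geq7m_j$. Those of the second have valuation at least $9m_j-11m_l\geq7m_j$. Hence $\nu_r(y)\geq-m_{j-1}$, and
$$\nu_r\big(f(y)-f(y_{j-1})\big)\geq7m_j-(d-1)m_{j-1}\geq6m_j.$$
Both $f(y_{j-1})$ and $f(y_n)$ are divisible by $t^{6m_j}$. So $\nu_r(z)\geq6m_j-9m_j-\frac12\geq-4m_j$, and \eqref{tame} is proved.

\emph{Step 3: equations \eqref{e2} and \eqref{e3}.} Put $Y=\Delta y$, $H=\Delta(\chi-1)$ and $Z=\Delta z$. By \eqref{tame}, $\nu_r(xh^2)\geq m_1\geq8d+1$ for all $r\in\RR$. Apply Lemma \ref{norm} with $\ell=8d$ and $W=xX^2$, where $X=\Delta h$. It gives $U_X,V_X\in\OO_N[x]$ satisfying \eqref{e2}. In particular $xX^2\in\OO_N[x]$, so $X\in\OO_N[x]$. The two sides of \eqref{e3} differ by $\Delta^{d+2}f_\mu(y_n)$, which is divisible by $t^{m_{n+1}}$.

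\emph{Step 4: equation \eqref{e1}.} Let $\delta=\deg\Delta=16dn$ and $u=x/t^2$. As all $r\in\RR$ are at least $2$, we have $\Delta=t^{2\delta}\widetilde\Delta(u)$, where $\widetilde\Delta\in\kk[[t]][u]$ is distinguished of degree $\delta$. Let $\vartheta\in u\kk[[u]]$ satisfy $\vartheta^2+\vartheta+u=0$, and let $\rho$ be the remainder of the Weierstrass division of $\vartheta$ by $\widetilde\Delta$. Then $\rho^2+\rho+u=\widetilde\Delta\widetilde Q$, where $\rho,\widetilde Q\in\kk[[t]][u]$ have degree less than $\delta$. So \eqref{e1} holds with
$$\Theta=t\rho(x/t^2),\qquad Q=t^{2-2\delta}\widetilde Q(x/t^2),$$
and both lie in $t^{-4\delta}\OO_{N+1}$.

We have solved the system modulo $t^{m_{n+1}}\OO_{N+1}$ with unknowns in $t^{-64dn}\OO_{N+1}$. Since $m_{n+1}=G^{\circ n}(m_1)$, the proposition holds with $C=64d$.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{plower}

We show by induction on $N\geq1$ that every iterate of $A_{N+1}$ is realized in $N+1$ variables.

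The system $(Y_0Y_1-1,\ Y_2-Y_1^6,\ Y_2^6)$ realizes $n\mapsto 36n$ in one variable, by means of $(t^{-n},t^n,t^{6n})$. So for $N=1$ Proposition \ref{iteration} applies with $d=6$ and $G(n)=6n$. For $N\geq2$ it applies with $G=A_N$. Indeed $A_N^{\circ2}$ is realized by induction, it eventually exceeds $6A_N$, and $A_N$ eventually exceeds every linear function.

In both cases $G^{\circ j}(m_1)\geq A_{N+1}(j)$. So $F(n)=A_{N+1}(\lfloor n/C\rfloor)$ is realized in $N+1$ variables. For large $n$ we have $F(n)\geq Cn$, hence $F(F(n))\geq A_{N+1}(n)$. By Lemma \ref{compo}, $A_{N+1}$ and all its iterates are realized. This completes the induction.

Now let $N\geq2$ and let $f$, of degree at most $d$, realize $A_N^{\circ h}$ in $N$ variables. Consider the system $B^df(Y/B)$. For large $i$, take $y$ given by (ii) with $n=i$. Then $(B,Y)=(t^i,t^iy)$ has coordinates in $\OO_N$ and solves this system modulo $\m^{A_N^{\circ h}(i)}$. A zero congruent to it modulo $\m^{i+1}$ would have $B\neq0$, contrary to (i). Hence $\beta(i)\geq A_N^{\circ h}(i)$. Remark \ref{one} turns the system into one polynomial over $\Z[T]$, and Remark \ref{const} turns that into a polynomial over $\Z$.\qed

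\begin{remark}
Equations \eqref{e2} and \eqref{e3} are homogeneous in the unknowns, and they have only the trivial zero. Step 1 excludes $\Delta\neq0$, and if $\Delta=0$ the parity of the order in $x$ gives $X=U_X=V_X=0$. Our approximate zeros have $\ord\Delta\leq16dn$. Taking powers to equalize degrees and using Remark \ref{one}, we get for each $N\geq2$ a homogeneous polynomial over $\OO_N$ with an isolated zero, as in \cite[\S2]{Ro1}, such that $\beta(i)\geq A_N(\lfloor i/C\rfloor)$ for large $i$. By contrast, forms in two unknowns have an affine bound \cite{Ro3}.
\end{remark}

\section{Proof of Theorem \ref{upper}}\label{pupper}

\subsection*{Algebraic coefficients}
Let $B_N(s)$ be the least $M\geq s$, a priori possibly infinite, with the following property. For every field $\kk$ and every system over $\kk$ of degree at most $s$ in at most $s$ unknowns, each solution over $\OO_N$ modulo $\m^M$ is congruent modulo $\m^s$ to a zero.

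\begin{lemma}\label{weier}
There is a constant $\kappa=\kappa(N)$ such that the following holds with $\Psi_1(s)=3s$ and $\Psi_N(s)=s^\kappa B_{N-1}(s^\kappa)$ for $N\geq2$. Let $s\geq\max(2,n)$, let $g=(g_1,\dots,g_c)$ be polynomials of $\kk[Y_1,\dots,Y_n]$ of degree at most $s$, and let $\delta$ be a $c\times c$ minor of their Jacobian matrix. If $y\in\OO_N^n$ satisfies $\ord\delta(y)<s$ and $\ord g(y)\geq\Psi_N(s)$, then $y$ is congruent modulo $\m^s$ to a zero of $g$.
\end{lemma}

\begin{proof}
By Tougeron's implicit function theorem \cite[Lemma 5.11]{Ar1}, if $g(y')\equiv 0$ modulo $\delta(y')^2\m^s$, then $y'$ is congruent modulo $\m^s$ to a zero of $g$. This settles $N=1$. Let $N\geq2$ and $x=T_N$.

We first make $\delta(y)$ regular in $x$, in a way that also works over finite fields. Give $x$ the weight $1$, and give $T_j$, for $j<N$, an integer weight $w_j\in[2Ns,4Ns]$. The monomials of least weight in $\delta(y)$ have weight less than $4Ns^2$, so their exponents in $T_j$ are less than $2s$. With the other weights fixed, the least weight is a concave function of $w_j$ whose slopes are these exponents. So two such exponents can differ for fewer than $2s$ values of $w_j$. As $2s(N-1)<2Ns$, some choice of weights gives a unique monomial of least weight. After the automorphism $T_j\mapsto T_j+x^{w_j}$, the series $x^s\delta(y)^2$ is a unit times a distinguished polynomial $p\in\OO_{N-1}[x]$ of degree $m<9Ns^2$.

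Write $y=pq+\rho$, with $\rho\in\OO_{N-1}[x]^n$ of degree less than $m$. Consider a monic polynomial $p'$ of degree $m$ and an $n$-tuple $\rho'$ of polynomials of degree less than $m$. The conditions
$$p'\mid x^s\delta(\rho')^2,\qquad p'\mid g_l(\rho')\quad(1\leq l\leq c),$$
expressed by the vanishing of remainders, form a system over $\kk$ in the $(n+1)m$ coefficients of $p'$ and $\rho'$. Its degree is bounded by a polynomial in $s$. Choose $\kappa$ so that $s^\kappa$ bounds both this degree and $(n+1)m$.

Let $\m'$ be the maximal ideal of $\OO_{N-1}$. Since $\m^m\subset(p)+\m'\OO_N$, the pair $(p,\rho)$ solves this system to order at least $B_{N-1}(s^\kappa)$. So there is an exact solution $(p',\rho')$ congruent to it modulo $\m'^s$. Put $y'=p'q+\rho'$. Then $y'\equiv y$ modulo $\m'^s\OO_N$. The series $x^s\delta(y')^2$ is divisible by $p'$ and is regular of order $m$ in $x$, so it generates $(p')$. As $p'$ divides $g(y')$, Tougeron's theorem applies.
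\end{proof}

We use three facts about a system $f$ of degree at most $d$, with $d\geq3$, in $n$ unknowns over $\ovl\kk$.
\begin{itemize}
\item The degrees of the irreducible components of its zero set $V(f)$ add up to at most $d^n$ \cite{He}.
\item An irreducible variety of degree $D$ is the zero set of polynomials of degree at most $D$, and its linear projections have degree at most $D$ \cite{He}.
\item If $p$ vanishes on $V(f)$, then $p^{d^n}\in(f)$ \cite{Ko}.
\end{itemize}
Fix $n\geq1$, $d\geq3$ and $i$, and assume that $\Psi_N$ is finite. Put
$$d_0=d,\qquad d_{j+1}=d_j^{\,n^2+1},\qquad\Lambda=d_{n+1}^{\,2n},$$
$$M_{n+1}=i+\Lambda,\qquad M_j=\Lambda\,\Psi_N(M_{j+1}).$$

\begin{lemma}\label{descent}
Let $0\leq j\leq n+1$. Let $f$ be a system over $\ovl\kk$ in $n$ unknowns, of degree at most $d_j$, with $\dim V(f)\leq n-j$. If $y\in\OO_N^n$ and $\ord f(y)\geq M_j$, then $f$ has a zero in $\OO_N^n$ congruent to $y$ modulo $\m^{i+1}$.
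\end{lemma}

\begin{proof}
We use descending induction on $j$. If $V(f)$ is empty, in particular if $j=n+1$, there is no such $y$. Otherwise put $D=d_j^n$ and $s=M_{j+1}$. For a component $Z$ of $V(f)$, let $I_Z$ be the space of polynomials of degree at most $D$ vanishing on $Z$. For any choice of elements $p_Z\in I_Z$ we have $(\prod_Zp_Z)^D\in(f)$. There are at most $D$ components, and $D^2\leq\Lambda$. So for some $Z$ we have $\ord p(y)\geq\Psi_N(s)\geq s$ for all $p\in I_Z$.

If some polynomial $q$ of degree at most $d_{j+1}$, not vanishing on $Z$, has $\ord q(y)\geq s$, we apply the induction hypothesis to $(I_Z,q)$. So assume that there is no such $q$. We may also assume that $r=\dim Z<n$, and that $Y_1,\dots,Y_r$ is a separating transcendence basis of $\ovl\kk(Z)$.

For $l>r$ let $g_l\in I_Z$ be the irreducible relation between $Y_1,\dots,Y_r,Y_l$ on $Z$. Expand $g_l$ in a basis of $\ovl\kk$ over $\kk$. Since $y$ has coefficients in $\kk$, each component has order at least $s$ at $y$. By our assumption it vanishes on $Z$, so it is a scalar multiple of $g_l$. We may therefore take $g_l\in\kk[Y]$.

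The minor $\delta=\prod_{l>r}\partial g_l/\partial Y_l$ does not vanish on $Z$, so $Z$ is a component of $V(g)$. Choose $q$ of degree at most $D^n$ vanishing on the other components and not on $Z$. Since $\deg(q\delta)\leq D^n+nD\leq d_{j+1}$, we have $\ord(q\delta)(y)<s$. Lemma \ref{weier} gives a zero $\ovl y$ of $g$ congruent to $y$ modulo $\m^s$, and then $q(\ovl y)\neq0$. As $qf$ vanishes on $V(g)$, we get $f(\ovl y)=0$.
\end{proof}

For $N=1$ we have $M_0=(3\Lambda)^{n+1}(i+\Lambda)$. Taking $n=d=i=s$ gives $B_1\in\CC_2$. Let $N\geq2$ and suppose that $B_{N-1}\in\CC_N$. Then $s\Psi_N(s)\leq A_N^{\circ a}(s)$ for some $a=a(N)$, so
$$M_0\leq A_N^{\circ a(n+1)}(i+\Lambda)\leq A_{N+1}\big(a(n+1)+i+\Lambda\big).$$
The first inequality proves (a) for constant coefficients. The second, with $n=d=i=s$, continues the induction:
\begin{equation}\label{unif}
B_N\in\CC_{N+1}.
\end{equation}

Finally, replace each algebraic coefficient $\xi$ of a system by a new unknown, subject to a nonzero polynomial equation over $\kk[T]$ that $\xi$ satisfies. For large $i$, $\xi$ is the only root of this equation in its class modulo $\m^{i+1}$. So for large $i$ the Artin function does not decrease, and Remark \ref{const} completes the proof of (a).\qed

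\subsection*{Two variables}
Let $\operatorname{char}\kk=0$ and $R=\OO_2=\kk[[t,x]]$. We shall lift approximate zeros to a resolution of singularities by extracting approximate common factors.

\begin{lemma}\label{gcd}
Let $s,\lambda\geq1$ and let $z$ be a tuple of elements of $R$ with $\ord z\leq s$. If $\m^{s^3\lambda}\not\subset(z)$, there is $p\in\m$ such that $(z)\subset(p)+\m^\lambda$.
\end{lemma}

\begin{proof}
After a linear change of variables, some $z_j$ is a unit times a distinguished polynomial $p_0$ of degree between $1$ and $s$. Let $\nu$ be the $t$-adic valuation on an algebraic closure of $\kk((t))$. Suppose that $\nu(z(\alpha))\leq s\lambda$ for every root $\alpha$ of $p_0$. Then the same holds for a general $\kk$-linear combination of the $z_j$. Its norm from $R/(p_0)$ to $\kk[[t]]$ lies in $(z)$ and has order at most $s^2\lambda$. As $\m^s\subset(p_0,t)$, we get $\m^{s^3\lambda}\subset(z)$, a contradiction.

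So $\nu(z(\alpha))\geq s\lambda$ for some root $\alpha$ of $p_0$. Let $p$ be a distinguished polynomial of least degree $a\geq1$ such that $\nu(p(\alpha))\geq a\lambda$. Then $a\leq s$. The remainder $\rho$ of any $z_j$ modulo $p$ satisfies $\nu(\rho(\alpha))\geq a\lambda$. If $\rho\neq0$, it is a unit times $t^bp'$, where $p'$ is $1$ or distinguished of degree less than $a$. By minimality $\nu(p'(\alpha))\leq(a-1)\lambda$, so $b\geq\lambda$.
\end{proof}

\begin{lemma}\label{reg}
Let $I'$ be an ideal of $R[Y,Z]$ such that $\operatorname{Spec}R[Y,Z]/I'$ is regular outside $V(Z)$. There is $c\geq1$ with the following property. If $L\geq1$ and $w=(y,z)$ satisfies $\m^L\subset(z)$ and $I'(w)\subset\m^{cL}$, then $w$ is congruent modulo $\m^L$ to a zero of $I'$.
\end{lemma}

\begin{proof}
Fix generators of $I'$. Elkik's ideal is $H=\sum_g\mathfrak d_g\cdot((g):I')$. Here $g$ runs over the subfamilies of the generators, and $\mathfrak d_g$ is generated by the minors of size $\#g$ of the Jacobian matrix of $g$ with respect to $(Y,Z)$. We use \cite[Lemme 1]{El} in the following form. Over a Noetherian ring complete with respect to a non-zero-divisor $\tau$, if $\tau^h\in H(w)$ and $I'(w)\subset(\tau^{3h})$, with $h\geq1$, then $w$ is congruent modulo $\tau^{2h}$ to a zero of $I'$.

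Define $H^+$ in the same way as $H$, but with the derivatives in $t$ and $x$ included. In characteristic zero, the Jacobian matrix in $(t,x,Y,Z)$ of a prime $\mathfrak P$ of $R[Y,Z]$ has rank $\operatorname{ht}\mathfrak P$ modulo $\mathfrak P$. This follows from the Jacobian criteria \cite[\S30]{Ma}, applied to $\mathfrak P\cap R$ and to the fibre over it. So $H^+$ vanishes at no regular point, and $(Z)^e\subset H^++I'$ for some $e\geq1$.

Put $c=6e$ and $h=eL$. Differentiate the relations $I'(w)\subset\m^{6h}$ with respect to $t$ and $x$. This shows that, at $w$ and modulo $\m^{6h-1}$, the two extra columns of the Jacobian matrix are combinations of the others. Hence $\m^h\subset H(w)+\m^{6h-1}$, and $\m^h\subset H(w)$ by Nakayama's lemma.

We have $I'(w)\subset(t^{3h},x^{3h})$. Elkik's lemma over $R/(x^{3h})$, with $\tau=t$, gives $w'\equiv w$ modulo $t^{2h}$ such that $I'(w')\subset(x^{3h})$. By Nakayama's lemma again, $\m^h\subset H(w')$. We conclude by Elkik's lemma over $R$, with $\tau=x$.
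\end{proof}

We prove (b) by Noetherian induction on the ideal $I=(f)\subsetneq R[Y]$, writing $\beta_I$ for its Artin function. If $I$ is not prime, it contains the product of two strictly larger ideals $I_1$ and $I_2$, and $\beta_I\leq\beta_{I_1}+\beta_{I_2}$. So let $I$ be prime. By Hironaka's theorem \cite{Hi}, there is a tuple $g$ of polynomials, not all in $I$, such that the blow-up of $(g)$ in $\operatorname{Spec}R[Y]/I$ is regular. Write the Rees algebra of $(g)$ as $R[Y,Z]/I'$. The ideal $I'$ contains $I$. It has generators $f'_\mu$ which are homogeneous in $Z$, say of degrees at most $d$, and satisfy $f'_\mu(Y,g(Y))\in I$. Outside $V(Z)$ the spectrum of the Rees algebra is a $\mathbb G_m$-bundle over the blow-up, so Lemma \ref{reg} provides a constant $c$.

Given $i$, put
$$s=\max\big(\beta_{I+(g)}(i),\,i+1\big),\qquad\lambda_j=\big((c+d+1)s^3\big)^{s+2-j}\quad(0\leq j\leq s+1).$$
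It suffices to show that $\beta_I(i)\leq\lambda_0$. Let $I(y)\subset\m^{\lambda_0}$. If $\ord g(y)>s$, the definition of $s$ gives the required zero. So assume that $\ord g(y)\leq s$.

Take the largest $j\leq s+1$ for which there are $p\in\m^j$ and a tuple $z$ with $g(y)\equiv pz$ modulo $\m^{\lambda_j}$. The value $j=0$ qualifies. Since $\lambda_j>s$, we have $\ord p+\ord z\leq s$, and in particular $j\leq s$. Put $L=s^3\lambda_{j+1}$. By Lemma \ref{gcd} and the maximality of $j$, we have $\m^L\subset(z)$. Moreover $f'_\mu(y,pz)\in\m^{\lambda_j}$, so by homogeneity
$$\ord f'_\mu(y,z)\geq\lambda_j-ds\geq cL.$$
Lemma \ref{reg} gives a zero of $I$ congruent to $y$ modulo $\m^L\subset\m^{i+1}$.\qed

\section{Proof of Theorem \ref{wild}}\label{pwild}

Setting $T_4=\dots=T_N=0$ shows that the Artin function of a system over $\OO_3$ does not decrease when we pass to $\OO_N$. So let $N=3$. We construct a system depending on a series $\xi\in\kk[[t]]$, which has a nondegenerate zero for only countably many $\xi$. We then choose $\xi$ in the manner of a Liouville number.

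Let $E$ be an elliptic curve over $\kk$, with Weierstrass equation $\Phi(X,Y,Z)=0$ and origin $O=(0:1:0)$. Put
$$R=\kk[[t,X,Y,Z]]/(\Phi),\qquad\p=(X,Y,Z),\qquad K=\kk((t)).$$
The ring $R$ is free over $\OO_3=\kk[[t,Y,Z]]$, with basis $1,X,X^2$. So a system over $R$ is a system over $\OO_3$ in three times as many unknowns. A nonzero $f\in R$ has a $\p$-adic initial form $\ini(f)$, which is a section of some $\OO(m)$ on $E_K$, and $\ini$ is multiplicative.

Call $(a,b,c)\in R^3$ \emph{nondegenerate} if $\m^iR\subset(t,a,b,c)$ for some $i$. By Nakayama's lemma this inclusion persists when the triple is changed modulo $\m^{i+1}R$.

\begin{lemma}\label{rigid}
Let $(a,b,c)$ be nondegenerate and satisfy
\begin{equation}\label{s1}
\Phi(a,b,c)=0,\qquad a,c\in(X,Z),\qquad b\in\p.
\end{equation}
Then $c\neq0$, and $\ini(c)$ vanishes only at torsion points of $E_K$.
\end{lemma}

\begin{proof}
We have $\dim R/(a,b,c)\leq1$, so $\p$ is a minimal prime of $(a,b,c)$. Hence $a,b,c$ generate an ideal of finite colength in the completion $K[[X,Y,Z]]/(\Phi)$ of $R_\p$. The blow-up $S$ of the closed point of this cone is a regular surface with exceptional curve $E_K$.

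The rational map $(a:b:c)$ from $S$ to $E_K$ is a morphism. Indeed, its indeterminacies are removed by blowing up closed points, and the projective lines so created are contracted, because $E$ has genus one. So the ideal $(a,b,c)\OO_S$ is invertible. It vanishes exactly on $E_K$, so it equals $\OO_S(-mE_K)$ for some $m\geq1$.

Therefore $a,b,c$ have $\p$-adic order at least $m$, and their components of degree $m$ have no common zero on $E_K$. These components define a morphism $\phi:E_K\to E_K$ with $\phi^*\OO(1)=\OO(m)$. It is not constant, and it fixes $O$ because $a,c\in(X,Z)$. So it is an isogeny. The component of degree $m$ of $c$ vanishes exactly on its kernel.
\end{proof}

Multiplication by $n\geq1$ satisfies $[n]^*\OO(1)\simeq\OO(n^2)$, and every section of $\OO(m)$ on $E$ is given by a form of degree $m$. So $[n]$ is given by forms $a_n,b_n,c_n$ of degree $n^2$ over $\kk$ with no common zero on $E$. They make a nondegenerate solution of \eqref{s1}, and $c_n$ has divisor $3[n]^*(O)$.

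Fix a nonconstant $w\in\kk(E)$ with $w(O)=1$ whose zeros and poles are torsion points. For instance, take a constant multiple of $(c_q/Z)^{q'^2-1}/(c_{q'}/Z)^{q^2-1}$, where $q\neq q'$ are primes invertible in $\kk$. Let $e$ bound the orders of its zeros and poles over $\ovl\kk$. Let $\GG$ be the set of $\varphi\in\kk(E)$ with $\varphi(O)=1$ whose zeros and poles are torsion points and have order at most $e$. We expand functions at $O$ in the parameter $z=X/Y$.

\begin{lemma}\label{dense}
For all $\varphi\in\GG$ and $M\geq1$ there is $\psi\in\kk(E)$ such that $\psi\neq1$, $\psi\equiv1$ modulo $z^M$, and $\varphi\psi\in\GG$.
\end{lemma}

\begin{proof}
Let $L$ be a positive multiple of $(2^M)!$, and of $\operatorname{char}\kk$ if this is positive, such that $E[L]$ contains the zeros and poles of $w$ and $\varphi$. For $J\subset\{0,\dots,M-1\}$ put
$$n_J=1+L+L\sum_{j\in J}2^j.$$
These integers are pairwise coprime, since a prime dividing the difference of two of them divides $L$. The map $[n_J]$ is \'etale, has degree greater than $1$, and fixes $E[L]$ pointwise. So $w_J=(w\circ[n_J])/w$ is not constant, and its zeros and poles have order at most $e$ and lie in $E[Ln_J]\setminus E[L]$. These sets are pairwise disjoint. Hence
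$$\psi=\prod_Jw_J^{(-1)^{\#J}}=\prod_J(w\circ[n_J])^{(-1)^{\#J}}$$
is not constant, and $\varphi\psi\in\GG$.

Let $\oplus$ be the formal group law of $E$. The series
$$\prod_Jw\Big(u\oplus\bigoplus_{j\in J}u_j\Big)^{(-1)^{\#J}}$$
equals $1$ when any $u_j$ is set to $0$. So it is congruent to $1$ modulo $u_0\cdots u_{M-1}$. Substituting $u=[1+L](z)$ and $u_j=[2^jL](z)$ gives $\psi\equiv1$ modulo $z^M$.
\end{proof}

Let $\zeta(z)\in\kk[[z]]$ be the expansion of $Z/Y$. For $j=1,2$ put
$$P_j=(t^j:1:\zeta(t^j))\in E(K),\qquad\q_j=(X-t^jY,\ Z-\zeta(t^j)Y)\subset R.$$
The points $P_j$ are not defined over $\ovl\kk$, so they are not torsion. We have $R/\q_j=\kk[[t,Y]]$, and a form $F$ of degree $m$ maps to $F(P_j)Y^m$. For $\xi\in\kk[[t]]$, let $\Sigma_\xi$ be the system consisting of \eqref{s1} and
$$c^{2e}\in(f),\qquad f-c^e\in\q_2,\qquad f-\xi c^e\in\q_1.$$
Each membership is written as an equation with auxiliary unknowns. We need two facts.

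\emph{The set $\Xi$ of those $\xi$ for which $\Sigma_\xi$ has a zero with $(a,b,c)$ nondegenerate is countable.} For such a zero, $\ini(c)$ and $\ini(f)$ vanish only at torsion points, by Lemma \ref{rigid}. In particular they do not vanish at $P_1$ or $P_2$. The condition modulo $\q_2$ shows that $\ini(f)$ and $\ini(c)^e$ have the same degree, and that their quotient $\varphi\in K(E)$ satisfies $\varphi(P_2)=1$. The condition modulo $\q_1$ gives $\xi=\varphi(P_1)$. So $\xi$ is determined by the divisor of $\varphi$, which is supported on the countable set of torsion points.

\emph{The set $\Gamma=\{\varphi(P_1)/\varphi(P_2):\varphi\in\GG\}$ is contained in $\Xi$ and has no isolated point.} Given $\varphi\in\GG$, choose $n$ such that $E[n]$ contains its zeros and poles. Then $\varphi c_n^e$ and $\varphi^{-1}c_n^e$ are forms, and $\varphi(P_2)$ is a unit of $\kk[[t]]$. So $(a_n,b_n,c_n)$ and $f=\varphi c_n^e/\varphi(P_2)$ give the required zero. For $\psi$ as in Lemma \ref{dense}, the order of $\psi(P_1)/\psi(P_2)-1$ in $t$ equals the order of $\psi-1$ in $z$. This is finite and at least $M$, so no point of $\Gamma$ is isolated.

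For $\gamma\in\Gamma$, fix a nondegenerate zero of $\Sigma_\gamma$ and an integer $i(\gamma)$ such that $\m^{i(\gamma)}R\subset(t,a,b,c)$. This zero solves $\Sigma_\xi$ modulo $\xi-\gamma$. If $\xi\notin\Xi$, no zero of $\Sigma_\xi$ is congruent to it modulo $\m^{i(\gamma)+1}$. So the Artin function of $\Sigma_\xi$ satisfies
\begin{equation}\label{liou}
\beta_\xi(i)\geq\ord(\xi-\gamma)\qquad\text{for }\xi\notin\Xi,\ \gamma\in\Gamma,\ i\geq i(\gamma).
\end{equation}

We may assume that $\theta$ is nondecreasing. Enumerate $\Xi$ as $\eta_0,\eta_1,\dots$. We choose $\gamma_j\in\Gamma$ and strictly increasing sequences of integers $i_j\geq i(\gamma_j)$ and $\rho_j\geq\theta(i_{j+1})$ such that
$$\gamma_{j+2}\equiv\gamma_j\not\equiv\eta_{\lfloor j/2\rfloor}\pmod{t^{\rho_j}}.$$
As $\Gamma$ is nonempty and has no isolated point, this can be done in the order $\gamma_0,i_0,\gamma_1,i_1,\rho_0,\gamma_2,i_2,\rho_1,\dots$, always taking $\gamma_j\neq\eta_{\lfloor j/2\rfloor}$. The even and odd subsequences converge to series $\xi_0$ and $\xi_1$ outside $\Xi$. For $i_j\leq i<i_{j+1}$, inequality \eqref{liou} gives
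$$\max\big(\beta_{\xi_0}(i),\beta_{\xi_1}(i)\big)\geq\rho_j\geq\theta(i).$$
Take the union of $\Sigma_{\xi_0}$ and $\Sigma_{\xi_1}$, in disjoint sets of unknowns. Each has the trivial zero, so the Artin function of the union is at least this maximum. Remark \ref{one} completes the proof.\qed

\section{Application: non-existence of a primitive recursive bound in Artin's theorem}

Artin \cite{Ar1} proved that the uniform bound $B_N(s)$ of Section \ref{pupper} is finite, and Lascar \cite{La} that it has a recursive majorant. We can now place it in the hierarchy.

\begin{theorem}
For every $N\geq2$, the function $B_N$ belongs to $\CC_{N+1}$ and not to $\CC_N$. No primitive recursive function of $(N,s)$ bounds $B_N(s)$.
\end{theorem}

\begin{proof}
The upper bound is \eqref{unif}. The Artin function of a polynomial over $\Z$ is less than $B_N(i+1)$ for large $i$. By Theorem \ref{lower}, $B_N(i+1)$ therefore eventually exceeds every iterate of $A_N$, so $B_N\notin\CC_N$.

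A primitive recursive function of $(N,s)$ is at most $F(N+s)$, for some $N_0\geq2$ and some $F\in\CC_{N_0}$ \cite{Grz}. If it bounded $B_N(s)$, we would have $B_{N_0}\in\CC_{N_0}$.
\end{proof}

\end{document}
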